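\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{mthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\un}{\underline{n}}

\title[Discrete Multiple Hilbert Transforms]{Discrete Analogues in Harmonic Analysis:
Multiple Hilbert Transforms Along Polynomial Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a polynomial map $P:\Z^k\to\Z^d$, consider the discrete multiple Hilbert transform
\[
H^Pf(x)=\mathrm{p.v.}\sum_{t_1\cdots t_k\neq0}\frac{f(x-P(t))}{t_1\cdots t_k}.
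\]
Kim and Song asked whether the principal value always exists, and which maps $P$ make it bounded on some $\ell^p$. We prove that it exists, and give a necessary and sufficient condition for boundedness when $k=2$. For large $k$, we prove that no algorithm can decide boundedness. For every $k$, we characterize the polynomial graphs along which odd product kernels are uniformly bounded on $\ell^p$, $1<p<\infty$. The proof combines Krause's arithmetic coefficient norm with a non-concentration estimate for the coefficients of the integer slices of $P$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our subject is the family of discrete singular Radon transforms
\[
T^P_{K,N}f(x):=\sum_{t\in\Z^k,\ 1\le|t_i|\le N_i}f(x-P(t))K(t),\qquad x\in\Z^d,
\]
where $P=(P_1,\dots,P_d)$ has components in $\Z[t_1,\dots,t_k]$ and $K$ is an \emph{odd product kernel}. By this we mean a smooth function on $(\R\smallsetminus0)^k$, odd in each variable, with
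\[
\|K\|:=\max_{a\in\{0,1\}^k}\ \sup_t\ |\partial^aK(t)|\prod_{i}|t_i|^{1+a_i}<\infty.
\]
For $K(t)=1/(t_1\cdots t_k)$ we write $H_N^P$, and we let $H^Pf$ be the pointwise limit of $H^P_Nf$ as $\min_iN_i\to\infty$. We call $P$ a \emph{graph} if its first $k$ components are $t_1,\dots,t_k$.

\subsection{History}
In Euclidean space, the Hilbert transform along any polynomial curve is bounded on $L^p$, $1<p<\infty$. With several parameters this fails, and the parity of the exponents matters. Ricci and Stein \cite{RS} treated monomial graphs. For an individual surface $(t_1,t_2,\varphi(t))$, Carbery, Wainger and Wright \cite{CWW1} showed that the local operator is bounded exactly when each vertex of the Newton diagram has an even entry; Patel \cite{Pa} treated the global operator. With three parameters the answer depends on the coefficients as well \cite{CWW2}. Kim \cite{Ki} characterized, through a parity condition on faces of Newton polyhedra, the sets of exponents that give bounded operators for all choices of coefficients.

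\subsection{Discrete Harmonic Analysis}
For $k=1$, the $\ell^2$ bound for $H^P$ is due to Arkhipov and Oskolkov \cite{AO}, and the $\ell^p$ bounds to Ionescu and Wainger \cite{IW}. For $k=2$, Garaev \cite{G} showed that the multipliers of $H_N^P$ are unbounded when $P=t_1t_2$. A multi-parameter circle method was developed for positive averages in \cite{BMSW,H+}, and Kim and Song \cite{KS} brought it to bear on $H^P$. They proved $\ell^p$ bounds for monomial maps in which each exponent has at most one odd entry. They have also given a sufficient condition for the surfaces $(t_1,t_2,\varphi(t))$, see \cite[\S1.3]{KS}.

In \cite[Question 1.1]{KS} they ask whether $H^Pf$ exists for every $P$ and every rapidly decreasing $f$, and whether one can characterize the maps $P$ for which $H^P$ is bounded on $\ell^p$ for some $1<p<\infty$. They note that the second question is open for $k=2$, even for the surfaces just mentioned.

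\subsection{Main Results}
The first question has an elementary answer.

\begin{mthm}\label{t:exist}
For every $P$ and every $f\in\ell^1(\Z^d)$, the limit $H^Pf(x)$ exists at every $x$.
\end{mthm}

For the second, let $S\subset\{1,\dots,k\}$ be nonempty, and let $W$ be a real vector space of polynomials in $(t_i)_{i\in S}$ without constant term. For $x\in(0,\infty)^S$ and $0\ne w=\sum w_\gamma t^\gamma$, the \emph{initial form} $\ini_xw$ is the sum of the terms of $w$ for which $\gamma\cdot x$ is largest. Let $\ini_xW$ be the span of the initial forms of elements of $W$. A \emph{reversal} of a polynomial $Q$ is a sign vector $\epsilon\in\{\pm1\}^S$ with $\prod\epsilon_i=-1$ and $Q(\epsilon t)=Q(t)$.

\begin{definition}
The space $W$ is \emph{admissible} if, for every $x\in(0,\infty)^S$, each $Q\in\ini_xW$ whose exponents do not span $\R^S$ has a reversal. The map $P$ is \emph{admissible} if all of its \emph{integer slices}
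\[
W_z:=\operatorname{span}_\R\{P_i(\cdot,z)-P_i(0,z):1\le i\le d\},\qquad S\ne\emptyset,\quad z\in(\Z\smallsetminus0)^{S^c},
\]
are admissible. When $S=\{1,\dots,k\}$ we write $W_P$ for the slice.
\end{definition}

For one space $W$ this is a finite condition, of the kind found in \cite{Ki}, and it always holds if $|S|=1$. The arithmetic lies in imposing it on every integer slice.

\begin{mthm}\label{t:main}
If $P$ is admissible and $1<p<\infty$, then, uniformly in $K$ and $N$,
\begin{equation}\label{e:main}
\|T^P_{K,N}f\|_{\ell^p(\Z^d)}\lesssim_{P,p}\|K\|\cdot\|f\|_{\ell^p(\Z^d)}.
\end{equation}
Conversely, if $P$ is a graph and \eqref{e:main} holds for some $p$, then $P$ is admissible.
\end{mthm}

This contains the $\ell^p$ bounds of \cite{KS}. Indeed, if each exponent of $Q$ has at most one odd entry and $Q$ has no reversal, then every coordinate vector is congruent mod $2$ to an exponent of $Q$, so the exponents span.

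With two parameters the answer is simpler. Say that $w(t_1,t_2)$ has an \emph{odd vertex} if some initial form $\ini_xw$ is a single term $w_\gamma t^\gamma$ with $\gamma_1,\gamma_2$ both odd.

\begin{mthm}\label{t:two}
Let $k=2$ and $1<p<\infty$. The operators $H_N^P$ are uniformly bounded on $\ell^p$ if and only if no real linear combination of $P_1,\dots,P_d$ has an odd vertex. If $P$ is a graph, this is also equivalent to the boundedness of $H^P$ on $\ell^p$.
\end{mthm}

In particular, Kim and Song's sufficient condition for $(t_1,t_2,\varphi(t))$, that $\varphi$ have no odd vertex, is necessary.

If $P$ is not a graph, different odd vertices can cancel in the limit. To describe this, let $\Gamma_P$ be the set of exponents occurring in $W_P$. Let $\mathcal R$ be the set of primitive vectors $v\in\Z^2$ with positive odd entries that have a multiple in $\Gamma_P$. For $u\in[0,\infty)^{\Gamma_P}$ and $v\in\mathcal R$, put $y_v(u):=\min\{u_{jv}/j:jv\in\Gamma_P\}$ and
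\[
\ell_v(u):=\frac1{\sqrt{v_1^2+v_2^2}}\cdot\operatorname{length}\big\{x\in[0,\infty)^2:\ v\cdot x=y_v(u),\ \ \gamma\cdot x\le u_\gamma\text{ for all }\gamma\in\Gamma_P\big\}.
\]
An \emph{arc} is a polynomial map $\lambda\mapsto\beta(\lambda)\in W_P$ such that, for each $\gamma\in\Gamma_P$, the coefficient $\beta_\gamma(\lambda)$ has lowest order term $c_\gamma\lambda^{u_\gamma}$ with $c_\gamma\ne0$ and $u_\gamma\ge1$. Its \emph{residue} is
\[
\sum_{v\in\mathcal R}\ell_v(u)J(g_v),\qquad g_v(s):=\sum_{j:\ u_{jv}=jy_v(u)}c_{jv}s^j,\qquad J(g):=\mathrm{p.v.}\int_\R e^{2\pi ig(s)}\frac{ds}s.
\]

\begin{mthm}\label{t:pv}
Let $k=2$. Then $H^P$ is bounded on $\ell^p$ for some $1<p<\infty$, or equivalently on $\ell^2$, if and only if every arc has residue zero.
\end{mthm}

Since $J(cs^j)=\pi i\operatorname{sgn}(c)/j$ for odd $j$, the polynomial $P=t_1^3t_2-2t_1t_2^3$ gives a bounded operator with unbounded truncations, whereas $t_1^3t_2+2t_1t_2^3$ gives an unbounded operator. Cancellation of this type appears for a single Euclidean phase in \cite{CWW3}.

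From three parameters on, boundedness is a Diophantine matter.

\begin{mthm}\label{t:undec}
Let $U\in\Z[t_3,\dots,t_k]$ be even in each variable, let $1<p<\infty$, and let
\[
P(t)=\big(t,\ t_1t_2+U(t_3,\dots,t_k)\,t_1^2t_2^2\big).
\]
Then $H^P$ is bounded on $\ell^p(\Z^{k+1})$ if and only if $U$ has no zero in $(\Z\smallsetminus0)^{k-2}$. Consequently, if $k$ and $D$ are large enough, no algorithm decides whether $H^{(t,\varphi(t))}$ is bounded on $\ell^p$ for a given $\varphi\in\Z[t_1,\dots,t_k]$ of degree at most $D$.
\end{mthm}

For example, $\varphi=t_1t_2+(t_3^2-a)t_1^2t_2^2$ gives a bounded operator exactly when the integer $a$ is not a positive square.

Theorems \ref{t:exist} and \ref{t:pv} answer the question of Kim and Song in full for $k=2$, and Theorem \ref{t:undec} rules out a decidable criterion for general $k$. For $k\ge3$ and the single kernel $1/(t_1\cdots t_k)$, admissibility is sufficient, but we do not claim that it is necessary.

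Our method comes from Krause's discrete Stein--Wainger theorem \cite{Kr}. He sorts scales by an arithmetic \emph{coefficient norm}, which controls exponential sums over boxes of any shape. When the coefficients of a phase depend polynomially on a parameter, he uses a \emph{non-concentration estimate} to show that few values of the parameter behave atypically. His parameter is the shift in a $TT^*$ kernel. Ours is the set of short variables, which we freeze, as is also done in \cite{BMSW,H+,KS}. On an admissible slice, only a few scales of the long variables contribute. Non-concentration shows that these scales are nearly the same for most slices, and so the freezing can be carried out in stages with summable errors.

\subsection{Structure}
In \S\ref{s:euc} we show how admissibility produces cancellation in oscillatory integrals;

In \S\ref{s:exp} we recall the coefficient norm and prove the non-concentration estimate;

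In \S\ref{s:freeze} we prove \eqref{e:main} for $p=2$, and in \S\ref{s:approx} for all $p$;

In \S\ref{s:nec} we prove the converse statements, and deduce Theorems \ref{t:two} and \ref{t:undec};

In \S\ref{s:pv} we prove Theorems \ref{t:exist} and \ref{t:pv}.

\subsection{Notation}
We write $e(s):=e^{2\pi is}$, and fix an integer $D\ge1$ that bounds the degree of $P$. Given $S$, let $\Gamma=\Gamma_S$ be the set of exponents in $\Z_{\ge0}^S$ of total degree between $1$ and $D$. A vector $\alpha\in\R^\Gamma$ is identified with the polynomial $\alpha(t)=\sum\alpha_\gamma t^\gamma$, and $|\alpha|$ is the largest modulus of a coefficient. For $x\in\R^S$, set
\[
(\delta_x\alpha)_\gamma:=2^{\gamma\cdot x}\alpha_\gamma.
\]
For $n\in\Z_{\ge0}^S$, set $\un:=\min n_i$, $|n|_1:=\sum n_i$, and
\[
I_n:=\{t\in\R^S:2^{n_i}\le|t_i|<2^{n_i+1}\}.
\]
A \emph{box at scale $n$} is a product of intervals inside $\prod[-2^{n_i+1},2^{n_i+1}]$. Sums over such sets run over lattice points. For $\theta\in\Q^\Gamma$, $q(\theta)$ is the least common denominator, and $G(\theta)$ is the mean of the periodic function $e(\theta(t))$ on $\Z^S$. We put $K_N:=K\cdot\one_{\{|t_i|\le N_i\ \forall i\}}$ and $\pi_z:=\prod_{i\notin S}|z_i|^{-1}$.

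The $L^p$ multiplier norm is $\|\cdot\|_{M_p}$; it dominates the supremum norm. The constants $c,C>0$ may change from line to line, and depend only on $k$ and $D$, except in \S\ref{s:pv}. Constants implied by $\lesssim$ and $O(\cdot)$ may also depend on $P$, $p$, and the parameter $B$ of \S\ref{s:freeze}.

\section{The Euclidean Model}\label{s:euc}

Fix a nonempty $S$. For every box $E$ at scale $n$, van der Corput's estimate \cite[Proposition 2.1]{SW} gives
\begin{equation}\label{e:vdc}
2^{-|n|_1}\Big|\int_Ee(\beta(t))\,dt\Big|\lesssim|\delta_n\beta|^{-c}.
\end{equation}
The integral of $e(\beta)$ against an odd kernel over $I_n$ is also small if $\delta_n\beta$ nearly has a reversal. The next lemma supplies such a reversal. We shall apply it to infinitely many slices, so we track the size of the coefficients.

\begin{lemma}[Approximate Reversals]\label{l:rev}
Let $L$ be large in terms of $k,D$, and let $r\ge1$. Let $W\subset\R^\Gamma$ be admissible and spanned by integer vectors of size at most $2^{2Dr}$. Suppose that $\un\ge Lr$, that $\beta\in W$ satisfies $|\delta_n\beta|\le2^r$, and that
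\[
\Omega:=\{\gamma:|(\delta_n\beta)_\gamma|\ge2^{-Lr}\}
\]
does not span $\R^S$. Then there is $\epsilon\in\{\pm1\}^S$ with $\prod\epsilon_i=-1$ such that $|(\delta_n\beta)_\gamma|\le2^{-r}$ whenever $\epsilon^\gamma=-1$.
\end{lemma}

\begin{proof}
Let $\mathcal D:=\Gamma-\Gamma$. Let $A$ be a large constant, on which $C$ will not depend, and assume $L\ge A^{\#\mathcal D+1}$. By pigeonholing, there is $\rho=A^ir$, $0\le i\le\#\mathcal D$, such that no $|v\cdot n|$ with $v\in\mathcal D$ lies in $(\rho,A\rho]$. Let $x$ be the projection of $n$ onto the orthogonal complement of $\{v\in\mathcal D:|v\cdot n|\le\rho\}$. Then $x$ is within $C\rho$ of $n$. Since $Lr\ge A\rho$, we have $x\in(0,\infty)^S$, and each $|v\cdot x|$, $v\in\mathcal D$, is either zero or at least $A\rho/2$.

List $\Gamma$ in non-increasing order of $\gamma\cdot x$, and let $\{w_i\}$ be the reduced echelon basis of $W$, with pivots $\gamma_i$. By Cramer's rule, its entries are fractions with a common denominator, and the numerators and the denominator are at most $2^{Cr}$. We have $\beta=\sum\beta_{\gamma_i}w_i$ and $|\delta_x\beta|\le2^{C\rho}$. Set
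\[
Q:=\sum_i2^{\gamma_i\cdot x}\beta_{\gamma_i}\ini_xw_i.
\]
The exponents of $w_i-\ini_xw_i$ satisfy $\gamma\cdot x\le\gamma_i\cdot x-A\rho/2$, so $|\delta_x\beta-Q|\le2^{(C-A/2)\rho}$. The coefficients of $\delta_x\beta$ outside $\Omega$ are at most $2^{C\rho-Lr}$. Hence those of $Q$ are at most $2^{(C-A/2)\rho}$.

Apply Cramer's rule to the map that restricts elements of $\operatorname{span}\{\ini_xw_i\}$ to $\Gamma\smallsetminus\Omega$. It gives an element of this span which agrees with $Q$ outside $\Omega$ and has size at most $2^{(C-A/2)\rho}$. Subtracting it from $Q$, we obtain $Q'\in\ini_xW$ with exponents in $\Omega$ and $|\delta_x\beta-Q'|\le2^{(C-A/2)\rho}$. By admissibility, $Q'$ has a reversal $\epsilon$. If $\epsilon^\gamma=-1$, then $Q'_\gamma=0$, and so $|(\delta_n\beta)_\gamma|\le2^{(C-A/2)\rho}\le2^{-r}$.
\end{proof}

From now on $L=L(k,D)$ is a fixed large integer, and $r$ is a positive integer. We next localize to the scales that Lemma \ref{l:rev} does not cover. Take a smooth $\eta$ with $\one_{[-1,1]}\le\eta\le\one_{(-2,2)}$, and define, for $y\in\R^\Gamma$,
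\[
\kappa(y):=\sum_{\Omega\subset\Gamma\text{ spanning }\R^S}\ \prod_{\gamma\in\Omega}\big(\eta(2^{-r}y_\gamma)-\eta(2^{Lr+1}y_\gamma)\big)\prod_{\gamma\notin\Omega}\eta(2^{Lr+1}y_\gamma).
\]
The terms are non-negative, and the sum over all $\Omega\subset\Gamma$ would be $\prod\eta(2^{-r}y_\gamma)$. Thus $0\le\kappa\le1$, and
\begin{align}
|y|\le2^r\text{ and }\{\gamma:|y_\gamma|\ge2^{-Lr}\}\text{ spans}\quad&\Longrightarrow\quad\kappa(y)=1,\label{e:k1}\\
\kappa(y)\ne0\quad&\Longrightarrow\quad|y|\le2^{r+1}\text{ and }\{\gamma:|y_\gamma|\ge2^{-Lr-1}\}\text{ spans}.\label{e:k2}
\end{align}

\begin{lemma}\label{l:Lp}
Let $\{b_n\}$ be finitely many functions with $|b_n|\le2^{-|n|_1}\one_{I_n}$. Then for $1<p<\infty$,
\[
\Big\|\sum_n\kappa(\delta_n\beta)\int b_n(t)e(\beta(t))\,dt\Big\|_{M_p(\R^\Gamma)}\lesssim r^{\#\Gamma}.
\]
\end{lemma}

\begin{proof}
We follow \cite{DR,RS}. Fix a spanning $\Omega$, and write each difference in $\kappa$ as $\sum_{l=-Lr}^r\psi(2^{-l}y_\gamma)$, where $\psi(y):=\eta(y)-\eta(2y)$. This produces $O(r^{\#\Gamma})$ operators of the form $\sum_n\sigma_n*\Delta_nf$. Here $\Delta_n$ has multiplier $\prod_{\gamma\in\Omega}\psi(2^{\gamma\cdot n-l_\gamma}\beta_\gamma)$. The measure $\sigma_n$ is the image of $b_n\,dt$ under $t\mapsto(t^\gamma)_{\gamma\in\Gamma}$, convolved with dilates of $\eta^\vee$ in the variables outside $\Omega$.

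The maximal theorem of Ricci and Stein \cite{RS} states that $\sup_n2^{-|n|_1}\int_{I_n}|f(x-(t^\gamma)_{\gamma})|\,dt$ is bounded on $L^p(\R^\Gamma)$ for $p>1$. Composing with the strong maximal function bounds $\sup_n|\sigma_n|*|f|$. So $(f_n)\mapsto(\sigma_n*f_n)$ is bounded on $L^p(\ell^\infty)$, and trivially on $L^p(\ell^p)$. It is therefore bounded on $L^p(\ell^2)$, by interpolation for $p\le2$ and by duality for $p\ge2$.

Since $\Omega$ spans, $n\mapsto(\gamma\cdot n)_{\gamma\in\Omega}$ is injective, and the $\Delta_n$ are distinct product Littlewood--Paley projections. Hence
\[
\Big\|\sum_n\sigma_n*\Delta_nf\Big\|_p\lesssim\Big\|\Big(\sum_n|\sigma_n*\Delta_nf|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_n|\Delta_nf|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p.\qedhere
\]
\end{proof}

\section{Exponential Sums and Non-Concentration}\label{s:exp}

We use the following variant of Krause's coefficient norm.

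\begin{definition}
The \emph{coefficient norm} of $\alpha\in\R^\Gamma$ at scale $n$ is
\[
\mathcal N_n(\alpha):=\min_{\theta\in\Q^\Gamma}\max\{q(\theta),|\delta_n(\alpha-\theta)|\}.
\]
\end{definition}

The inverse theorem \cite[Theorem A.1]{Kr}, which is credited there to Tao, then reads as follows.

\begin{thm}
For every box $E$ at scale $n$,
\begin{equation}\label{e:weyl}
2^{-|n|_1}\Big|\sum_{t\in E}e(\alpha(t))\Big|\lesssim\mathcal N_n(\alpha)^{-c}+2^{-c\un}.
\end{equation}
\end{thm}

Taking $\alpha=\theta$ and letting $\un\to\infty$ gives
\begin{equation}\label{e:gauss}
|G(\theta)|\lesssim q(\theta)^{-c}.
\end{equation}
Cutting $E$ into cubes of side $q(\theta)$ and a boundary layer gives the major arc formula
\begin{equation}\label{e:major}
2^{-|n|_1}\sum_{t\in E}e\big(\theta(t)+\beta(t)\big)=G(\theta)\,2^{-|n|_1}\int_Ee(\beta(t))\,dt+O\big(q(\theta)(1+|\delta_n\beta|)2^{-\un}\big).
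\end{equation}
Suppose that $\|K\|\le1$. By the fundamental theorem of calculus in each variable, $K_N(\cdot,z)\one_{I_n}$ is a superposition of the functions $2^{-|n|_1}\one_E$ with total mass $O(\pi_z)$. So \eqref{e:vdc}, \eqref{e:weyl} and \eqref{e:major} hold with this weight in place of $2^{-|n|_1}\one_E$, with bounds multiplied by $\pi_z$.

We now turn to non-concentration. The estimates in \cite[\S3]{Kr} show that a polynomial with large coefficient norm is rarely close to a fraction with small denominator. We need a version for all polynomials, which also records \emph{how} close. Let $\mathcal Q_r$ be the set of fractions with denominator at most $2^r$, and put
\[
\nu_r(a):=-\log_2\operatorname{dist}(a,\mathcal Q_r)\in[1,\infty].
\]
Call a set \emph{thin} if a nonzero polynomial of degree at most $D$ vanishes on it.

\begin{lemma}[Non-Concentration]\label{l:nonconc}
Let $g$ be a real polynomial of degree at most $D$ in at most $k$ variables, and let $Y$ be the set of lattice points with all $|y_i|\le2^{r+1}$. There are $\nu^*\in\R$ and a thin set $Z$ such that, for each $y\in Y\smallsetminus Z$, the value $\nu_r(g(y))$ is infinite or lies within $Cr$ of $\{0,\nu^*\}$.
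\end{lemma}

\begin{proof}
Let $M$ be the number of monomials of degree at most $D$. A subset of $Y$ that is not thin contains points $y^1,\dots,y^M$ whose matrix of monomials is invertible. This matrix has integer entries of size at most $2^{D(r+1)}$. So for a suitable $R=2^{Cr}\ge\max\{4,2^{Mr}\}$, its determinant has size at most $R$, and every polynomial $h$ of degree at most $D$ satisfies
\begin{equation}\label{e:interp}
R^{-1}\max_{y\in Y}|h(y)|\le|h|\le R\max_i|h(y^i)|.
\end{equation}

Let $Y':=\{y\in Y:\operatorname{dist}(g(y),\mathcal Q_r)<R^{-6}\}$. Outside $Y'$ we have $\nu_r(g(y))\le Cr$, so we are done if $Y'$ is thin. Otherwise, choose the $y^i$ in $Y'$, and let $g_0$ interpolate the elements of $\mathcal Q_r$ nearest to the $g(y^i)$. The coefficients of $g_0$ have a common denominator at most $R^2$. By \eqref{e:interp}, $h:=g-g_0$ is at most $R^{-4}$ in size on $Y$.

For $y\in Y'$, the fraction $g_0(y)$ is then at distance less than $R^{-3}$ from the element of $\mathcal Q_r$ nearest to $g(y)$, and so equals it. Thus $\nu_r(g(y))=-\log_2|h(y)|$ on $Y'$. If $h=0$, this is infinite. If not, $Z:=\{y\in Y:|h(y)|<|h|/R\}$ is thin by \eqref{e:interp}, and we take $\nu^*:=-\log_2|h|$.
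\end{proof}

\section{The Discrete Operator}\label{s:freeze}

Fix $K$ with $\|K\|\le1$, a truncation $N$, and $\xi\in\R^d$. For $n\in\Z^k_{\ge0}$, let $\E_n$ denote the average over $t\in I_n\cap\Z^k$. The multiplier of $T^P_{K,N}$ is the finite sum
\[
m(\xi)=\sum_n\E_nF,\qquad F(t):=2^{|n|_1+k}K_N(t)e(\xi\cdot P(t)),\qquad|F|\lesssim1.
\]

\subsection{Freezing the Short Variables}
Set $r_j:=L^{(k+1)j}$. Given $n$, let $r_j(n)$ be the first number $r$ among $r_j,Lr_j,\dots,L^kr_j$ such that no $n_i$ lies in $(r,Lr]$, and let
\[
S_j(n):=\{i:n_i>r_j(n)\}.
\]
The variables outside $S_j(n)$ are \emph{frozen at level $j$}. Since $r_j(n)<r_{j+1}$, a frozen variable stays frozen at later levels.

When $n$ and $j$ are understood, we write $r=r_j(n)$ and $S=S_j(n)$, we let $z$ denote the frozen variables, and we set
\[
n':=(n_i)_{i\in S},\qquad\alpha_z:=\xi\cdot\big(P(\cdot,z)-P(0,z)\big)\in W_z.
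\]
Thus $|z_i|<2^{r+1}$, while every entry of $n'$ exceeds $Lr$. Let $F_j$ be the conditional expectation of $F$ given $z$.

Let $B$ be a large integer. We use the Ionescu--Wainger theorem \cite[Theorem 1.5]{IW}, with their parameters $N=r^B$ and $\delta=1/(4B)$.

\begin{thm}[Ionescu--Wainger]\label{t:IW}
For $r$ large in terms of $B$, there is a $\Z^\Gamma$-periodic set $\Sigma\subset\Q^\Gamma$ with
\[
\{\theta:q(\theta)\le r^B\}\subset\Sigma\subset\{\theta:q(\theta)\le\exp(r^{1/4})\}
\]
and the following property. If $\mu$ is supported in $\{|\beta|\le\frac12\exp(-r^{1/2})\}$ and $\|\mu\|_{M_s(\R^\Gamma)}\le A_s$ for all $1<s<\infty$, then for $1<p<\infty$,
\[
\Big\|\sum_{\theta\in\Sigma}\mu(\cdot-\theta)\Big\|_{M_p(\Z^\Gamma)}\lesssim_{p,B,(A_s)}(\log r)^{8B}.
\]
\end{thm}

Choose $j_0\ge2$ so large that the following hold for $r\ge r_{j_0}$: Theorem \ref{t:IW} applies; $r^B\le\exp(r^{1/4})\le2^{r/2}$; and every slice with all $|z_i|<2^{r+1}$ is spanned by integer vectors of size at most $2^{2Dr}$. For $j\ge j_0$, define
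\[
\chi_j:=\sum_{\theta\in\Sigma}\kappa\big(\delta_{n'}(\alpha_z-\theta)\big)\quad\text{if }S\ne\emptyset,\qquad\chi_j:=1\quad\text{if }S=\emptyset.
\]
For each $n$, this is a function of the frozen variables. By \eqref{e:k2}, a nonzero term has
\begin{equation}\label{e:close}
|\alpha_z-\theta|\le2^{r+1-Lr}.
\end{equation}
So at most one term is nonzero, and $0\le\chi_j\le1$.

\begin{lemma}[Cancellation]\label{l:cancel}
If $S=\emptyset$ or $W_z$ is admissible, then $|F_j|(1-\chi_j)\lesssim r_j^{-cB}$.
\end{lemma}

\begin{proof}
Assume $S\ne\emptyset$. By \eqref{e:weyl}, we may suppose that $\mathcal N_{n'}(\alpha_z)\le r^B$. Write $\alpha_z=\theta+\beta$ with $q(\theta),|\delta_{n'}\beta|\le r^B$, so that $\theta\in\Sigma$.

The space $W_z$ is cut out by linear forms with integer coefficients of size at most $2^{Cr}$. Each form vanishes at $\alpha_z$. Its value at $\theta$ is therefore an element of $q(\theta)^{-1}\Z$ of size at most $2^{(C-L)r}$, which must be zero. Hence $\beta\in W_z$.

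If $\chi_j\ne1$, then \eqref{e:k1} shows that Lemma \ref{l:rev} applies to $\beta$. On $I_{n'}$, the resulting substitution $t\mapsto\epsilon t$ changes the sign of $K_N(t,z)$, and changes $\beta(t)$ by $O(2^{-r})$. Thus
\[
\Big|\int_{I_{n'}}K_N(t,z)e(\beta(t))\,dt\Big|\lesssim\pi_z2^{-r},
\]
and \eqref{e:major} gives $|F_j|\lesssim2^{-r}$.
\end{proof}

The next lemma says that $\chi_j$ lives on few scales, and that these can usually be predicted at an earlier level. It does not use admissibility.

\begin{lemma}[Counting]\label{l:count}
Let $j\ge j_0$ and $j'\in\{j-1,j-2\}$. For each $n$ there is a $\{0,1\}$-valued function $V$ of the variables frozen at level $j'$, such that
\[
\sum_n\E_n\chi_j+\sum_n\E_nV\lesssim r_j^{2k},\qquad\sum_n\E_n\big[\chi_j(1-V)\big]\lesssim r_j^{2k}2^{-r_{j-2}}.
\]
\end{lemma}

\begin{proof}
Sort the indices $n$ into $O(r_j^k)$ classes according to $r_j(n)$, $S_j(n)$, $S_{j'}(n)$, and the entries $n_i$ with $i\notin S_j(n)$. Fix a class. Within it only $n'$ varies, and the distribution of $z$ is fixed. If $S=\emptyset$, the class has one element, and we take $V=1$.

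Otherwise, suppose that $\chi_j\ne0$, and let $\theta$ give the nonzero term. By \eqref{e:close}, $\theta_\gamma$ is the element of $\mathcal Q_r$ nearest to $(\alpha_z)_\gamma$. So \eqref{e:k2} gives
\begin{equation}\label{e:vertex}
|\gamma\cdot n'-\nu_r((\alpha_z)_\gamma)|\le Lr+1\qquad\text{for all $\gamma$ in some spanning subset of }\Gamma.
\end{equation}
For each $z$, this allows only $O(r^k)$ values of $n'$, which bounds $\sum_n\E_n\chi_j$.

Write $z=(z_0,y)$, where $z_0$ consists of the variables frozen at level $j'$. Fix $z_0$, and apply Lemma \ref{l:nonconc} to each polynomial $y\mapsto(\alpha_{(z_0,y)})_\gamma$. We obtain numbers $\nu_\gamma^*$ and thin sets $Z_\gamma$, none of which depend on $n'$. (If there are no $y$ variables, the $Z_\gamma$ are empty.) Let $V$ be the indicator of the event that $\gamma\cdot n'$ is within $Cr+Lr+1$ of $\{0,\nu^*_\gamma\}$ for all $\gamma$ in some spanning set. For each $z_0$, this holds for $O(r^k)$ values of $n'$.

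By \eqref{e:vertex}, $\chi_j(1-V)$ vanishes unless $y\in\bigcup Z_\gamma$. The coordinates of $y$ are independent, and each is uniform on more than $2^{r_{j-2}}$ values. By the Schwartz--Zippel lemma, $\bigcup Z_\gamma$ has probability $O(2^{-r_{j-2}})$. For each such $y$ we still have $\sum_{n'}\chi_j\lesssim r^k$. Summing over the classes completes the proof.
\end{proof}

\subsection{The $\ell^2$ Estimate}

\begin{proposition}\label{p:step}
Let $j>j_0$, and let $X$ be a set of indices $n$ for which all slices arising at levels $j-1$ and $j$ are admissible. Then
\[
\sum_{n\in X}\big|\E_n[F(\chi_j-\chi_{j-1})]\big|\lesssim r_j^{2k-cB}.
\]
\end{proposition}

\begin{proof}
Take $V$ from Lemma \ref{l:count} with $j'=j-1$, and expand
\[
\chi_j-\chi_{j-1}=\chi_j(1-V)(1-\chi_{j-1})+V(1-\chi_{j-1})-(1-\chi_j)\big(\chi_{j-1}+V(1-\chi_{j-1})\big).
\]
The second term depends only on the variables frozen at level $j-1$, so we may replace $F$ by $F_{j-1}$ there. In the third term we may replace $F$ by $F_j$. By Lemma \ref{l:cancel},
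\[
\big|\E_n[F(\chi_j-\chi_{j-1})]\big|\lesssim\E_n[\chi_j(1-V)]+r_j^{-cB}\,\E_n[V+\chi_{j-1}].
\]
Now sum in $n$ and apply Lemma \ref{l:count}.
\end{proof}

Set $m^{(j)}(\xi):=\sum_n\E_n[F\chi_j]$. For large $j$, all variables in the support of $K_N$ are frozen, and $m^{(j)}=m$. So if $P$ is admissible and $B$ is large,
\begin{equation}\label{e:tail}
\|m-m^{(j)}\|_\infty\lesssim r_j^{2k-cB},\qquad j\ge j_0.
\end{equation}
Since $|m^{(j_0)}|\lesssim1$ by Lemma \ref{l:count}, this proves \eqref{e:main} for $p=2$.

\section{Approximations}\label{s:approx}

To interpolate, we replace $m^{(j)}$ by a multiplier whose $M_p$ norm grows like a fixed power of $r_j$.

\begin{proposition}\label{p:approx}
For $j\ge j_0$ there are multipliers $\mu^{(j)}$ such that, for all $1<p<\infty$,
\[
\|m^{(j)}-\mu^{(j)}\|_\infty\lesssim r_j^{2k}2^{-r_j/2},\qquad\|\mu^{(j)}\|_{M_p(\Z^d)}\lesssim r_j^C.
\]
The exponent $C$ does not depend on $B$.
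\end{proposition}

\begin{proof}
Group the terms of $m^{(j)}$ by the triple $(r,S,z)$. The sum of $\pi_z$ over all triples is $O(r_j^k)$. A triple with $S=\emptyset$ contributes $K_N(z)e(\xi\cdot P(z))$, which has norm at most $\pi_z$, and we leave it unchanged. Any other triple contributes $e(\xi\cdot P(0,z))$ times
\begin{equation}\label{e:triple}
\sum_{n'}\sum_{\theta\in\Sigma}\kappa\big(\delta_{n'}(\alpha_z-\theta)\big)\sum_{t\in I_{n'}}K_N(t,z)e(\alpha_z(t)),
\end{equation}
where $n'$ runs over a finite set that does not depend on $\xi$. With the same range of $n'$, define
\[
\mu_z(\beta):=\sum_{n'}\kappa(\delta_{n'}\beta)\int_{I_{n'}}K_N(t,z)e(\beta(t))\,dt.
\]
As in \cite{IW}, we represent the Gauss sums by one averaging operator: let $g(\alpha)$ be the mean of $e(\alpha(t))$ over the lattice points of $I_{(r,\dots,r)}$. We obtain $\mu^{(j)}$ by replacing \eqref{e:triple} with
\begin{equation}\label{e:model}
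g(\alpha_z)\sum_{\theta\in\Sigma}\mu_z(\alpha_z-\theta).
\end{equation}

Suppose that $\kappa(\delta_{n'}(\alpha_z-\theta))\ne0$, and recall that $q(\theta)\le2^{r/2}$. By \eqref{e:close} and \eqref{e:major}, $g(\alpha_z)=G(\theta)+O(2^{-r/2})$. By \eqref{e:k2} and \eqref{e:major}, the inner sum in \eqref{e:triple} is $G(\theta)$ times the corresponding integral in $\mu_z(\alpha_z-\theta)$, up to $O(\pi_z2^{-r})$. The total error is therefore $O(2^{-r_j/2}\sum_n\E_n\chi_j)$, and Lemma \ref{l:count} gives the first estimate.

By Lemma \ref{l:Lp}, $\|\mu_z\|_{M_s}\lesssim_s r^{\#\Gamma}\pi_z$ for $1<s<\infty$, and $\mu_z$ is supported in $\{|\beta|\le2^{r+1-Lr}\}$. Also $\|g\|_{M_p}\le1$. So by Theorem \ref{t:IW}, the smooth function \eqref{e:model} of $\alpha_z$ has $M_p(\Z^\Gamma)$ norm $O(r^C\pi_z)$. The map $\xi\mapsto\alpha_z$ is given by an integer matrix, and by transference, composing with it does not increase multiplier norms. Summing over the triples gives the second estimate.
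\end{proof}

\begin{proof}[Proof of \eqref{e:main}]
By \eqref{e:tail} and Proposition \ref{p:approx}, $\mu^{(j)}\to m$ uniformly. The difference $\mu^{(j)}-\mu^{(j-1)}$ has $M_2$ norm $O(r_j^{2k-cB})$, and $M_s$ norm $O(r_j^C)$ for each $1<s<\infty$. Given $p$, we interpolate and take $B$ large, so that its $M_p$ norm is $O(r_j^{-1})$. Summing over $j>j_0$ and adding $\mu^{(j_0)}$ gives $\|m\|_{M_p}\lesssim1$.
\end{proof}

In particular, by Theorem \ref{t:exist} and Fatou's lemma, $H^P$ is bounded on $\ell^p$ whenever $P$ is admissible.

\section{Necessary Conditions}\label{s:nec}

We begin with two observations. First, every $Q\in\ini_xW$ is a scaling limit of elements of $W$. If $Q=\sum\ini_xw_i$, and the exponents of $\ini_xw_i$ satisfy $\gamma\cdot x=d_i$, then
\begin{equation}\label{e:limit}
\beta_\lambda:=\sum_i2^{-\lambda d_i}w_i\in W,\qquad\delta_{\lambda x}\beta_\lambda\to Q\quad\text{as }\lambda\to\infty.
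\end{equation}
Second, if $P$ is a graph, then multiplying $K(t)$ by $e(\zeta\cdot t)$ conjugates the operator by a modulation. So multiplying $K$ by the Fourier transform of a measure of total variation one does not increase the operator norm. In particular, we may restrict the sum to a slice $\{t_{S^c}=z\}$.

For a polynomial $Q$, define
\[
\Theta_Q(y):=\sum_{\epsilon\in\{\pm1\}^S}\Big(\prod_i\epsilon_i\Big)e\big(Q((\epsilon_i2^{y_i})_{i\in S})\big),\qquad y\in\R^S.
\]

\begin{proof}[Proof of the converse in Theorem \ref{t:main}]
Suppose that $Q\in\ini_xW_z$ has no reversal, and that its exponents are orthogonal to some $v\ne0$. Choose $t=(2^{y_i})$ so that $Q(\epsilon t)=Q(t)$ only for those $\epsilon$ which leave $Q$ invariant. These all have product $+1$, so $\tau\mapsto e(-\tau Q(t))\Theta_{\tau Q}(y)$ has positive mean value on $\R$. After multiplying $Q$ by a scalar, we may thus assume that $\Theta_Q\not\equiv0$.

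For $\omega\in C_c^\infty(\R^S)$, the kernels
\[
K(t)=\frac{\omega\big((\log_2|t_i|-\lambda x_i)_{i\in S}\big)}{t_1\cdots t_k}
\]
satisfy $\|K\|\lesssim\|\omega\|_{C^k}$. Take $N$ large, restrict to the slice $z$, and evaluate the multiplier at a point where $\alpha_z=\beta_\lambda$. The result is a Riemann sum. Letting $\lambda\to\infty$ and using \eqref{e:main} and \eqref{e:limit}, we obtain
\[
\Big|\int\omega(y)\Theta_Q(y)\,dy\Big|\lesssim_z\|\omega\|_{C^k}.
\]
Choose $\omega$ for which the integral is nonzero, and add many disjoint translates of it in the direction $v$. The right side stays fixed. The left side tends to infinity, because $\Theta_Q$ is invariant under these translations. This is a contradiction.
\end{proof}

An odd vertex can be detected by the Hilbert kernel alone.

\begin{lemma}\label{l:odd}
Suppose that $|S|=2$ and that some element of $W_z$ has an odd vertex. If $P$ is a graph, then $H^P$ is unbounded on every $\ell^p$. If $k=2$, then the $H_N^P$ are not uniformly bounded on any $\ell^p$.
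\end{lemma}

\begin{proof}
Take $S=\{1,2\}$, and $Q=t^\gamma\in\ini_xW_z$ with $\gamma_1,\gamma_2$ odd. For $a\ge1$, let $h_a(s):=\eta(a^{-1}\log|s|)$. Every dilate $h$ of $h_a$ satisfies $\int_0^\infty(|h'(s)|+s|h''(s)|)\,ds\lesssim1$, and
\[
h(s)=-\int_0^\infty h'(R)\one_{|s|\le R}\,dR=\int_0^\infty Rh''(R)\Big(1-\frac{|s|}R\Big)_+dR.
\]
The first formula is a superposition of truncations. The second is a superposition of Fourier transforms of probability measures. So if either conclusion of the lemma failed, the sums
\[
\sum_{t_1t_2\ne0}h_a(2^{-\lambda x_1}t_1)h_a(2^{-\lambda x_2}t_2)\frac{e(\beta_\lambda(t))}{t_1t_2}
\]
would be bounded uniformly in $a$ and $\lambda$. As $\lambda\to\infty$, they tend to
\[
\iint h_a(t_1)h_a(t_2)\frac{e(t^\gamma)}{t_1t_2}\,dt=4ia\int_0^\infty\frac{\sin2\pi s}s\,\omega\Big(\frac{\log s}a\Big)\,ds,
\]
where $\omega\in C_c^\infty(\R)$ is the density of the image of $\eta(y_1)\eta(y_2)\,dy$ under $y\mapsto\gamma\cdot y$. Integration by parts shows that the last integral tends to $\frac\pi2\omega(0)>0$ as $a\to\infty$. This is a contradiction.
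\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
Lemma \ref{l:odd} gives necessity. Suppose that no element of $W_P$ has an odd vertex. By Theorem \ref{t:main}, it suffices to show that $W_P$ is admissible, since the other slices have $|S|=1$.

If the exponents of $Q\in\ini_xW_P$ do not span, they are multiples of one primitive vector $v$. If some $v_i$ is even, changing the sign of $t_i$ is a reversal. If only even multiples of $v$ occur, changing the sign of $t_1$ is a reversal. In the remaining case, $Q$ has an exponent $\gamma$ with odd entries, and no other exponent of $Q$ has the same weight $\gamma\cdot x$. Write $Q=\sum\ini_xw_i$, and let $w$ be the sum of those $w_i$ whose initial forms have this weight. Then $\ini_xw=Q_\gamma t^\gamma$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:undec}]
If $U(z)=0$ for some $z\in(\Z\smallsetminus0)^{k-2}$, then $t_1t_2\in W_z$, and Lemma \ref{l:odd} applies.

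Suppose that $U$ has no such zero, and consider any slice $W_z$. It is spanned by the $t_i$, $i\in S$, and by the part $w$ of $P_{k+1}(\cdot,z)$ of degree at least two. Each monomial of $w$ is even in every variable, except for $t_1t_2$ when $1,2\in S$. In that case $U$ does not vanish identically on the slice, so $w$ contains a monomial divisible by $t_1^2t_2^2$, and $t_1t_2$ occurs in no initial form.

Thus every $Q\in\ini_xW_z$ is a linear form plus a polynomial that is even in every variable. If all the linear coefficients are nonzero, the exponents of $Q$ span. If the coefficient of $t_i$ is zero, changing the sign of $t_i$ is a reversal. So $P$ is admissible, and $H^P$ is bounded.

By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{M}, no algorithm decides whether an integer polynomial $U_0(y_1,\dots,y_l)$ has an integer zero, even for a suitable fixed $l$ and a fixed bound on the degree. Every integer $y$ equals $a^2+b^2-c^2$ with $abc\ne0$: choose $a\ge1$ so that $a^2-y=2b+1\ge3$, and put $c=b+1$. The first part of the theorem, applied to
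\[
U=U_0(a_1^2+b_1^2-c_1^2,\dots,a_l^2+b_l^2-c_l^2),
\]
now gives the second.
\end{proof}

\section{Principal Values}\label{s:pv}

\subsection{The Proof of Theorem \ref{t:exist}}
The kernel of $H_N^P$ at $y\in\Z^d$ is the truncated sum of $\one_{P(t)=y}/(t_1\cdots t_k)$. By dominated convergence, it suffices to show that this converges and is bounded uniformly in $y$ and $N$. Set
\[
h(t):=\sum_{S\subset\{1,\dots,k\}}(-1)^{|S|}\,\one\big[P(\cdot,t_{S^c})\equiv y\big].
\]
The term $S=\emptyset$ is $\one_{P(t)=y}$. Every other term is independent of some variable, so its truncated sum against $1/(t_1\cdots t_k)$ vanishes. We may therefore replace $\one_{P(t)=y}$ by $h$.

Fix all variables but $t_i$, and pair each $S\not\ni i$ with $S\cup\{i\}$. Either both indicators are identically one, or the second is zero and the first is supported on at most $D$ values of $t_i$. So $h$ has at most $2^kD$ nonzero values on each line parallel to an axis. Hence
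\[
\sum_{t\in I_n}\frac{|h(t)|}{|t_1\cdots t_k|}\lesssim2^{-\max_in_i},
\]
which is summable in $n$. \qed

\subsection{Reduction to an Integral}
For the rest of the paper, $k=2$, $K=1/(t_1t_2)$, and all constants may depend on $P$. We may assume that $P(0)=0$ and $W:=W_P\ne0$. The multiplier $m=\sum_nm_n$, where $m_n:=\E_nF$, is a function of $\alpha=\xi\cdot P\in W$. The map $\xi\mapsto\alpha$ carries Haar measure on $\R^d/\Z^d$ to Haar measure on $W/(W\cap\Z^\Gamma)$. Put
\[
\Psi_n(\beta):=\int_{I_n}K_N(t)e(\beta(t))\,dt,\qquad\Psi:=\sum_n\Psi_n.
\]
Fix a large constant $A$. For each $s\ge1$, there is at most one $\theta_s\in\Q^\Gamma$ with
\[
2^{s-1}\le q(\theta_s)<2^s,\qquad|\alpha-\theta_s|\le2^{-As}.
\]
It lies in $W$, as in the proof of Lemma \ref{l:cancel}. Sums over $s$ omit the values for which $\theta_s$ does not exist.

\begin{lemma}\label{l:transfer}
Uniformly in $\alpha$ and $N$, we have $m=\sum_sG(\theta_s)\Psi(\alpha-\theta_s)+O(1)$.
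\end{lemma}

\begin{proof}
Set $s_n:=\lfloor\un/(2A)\rfloor$ and $\tilde m_n:=\sum_{s\le s_n}G(\theta_s)\Psi_n(\alpha-\theta_s)$. We first check that
\begin{equation}\label{e:single}
|m_n-\tilde m_n|\lesssim2^{-c\un}.
\end{equation}
If $\mathcal N_n(\alpha)\ge2^{s_n}$, both terms are this small, by \eqref{e:weyl}, \eqref{e:vdc} and \eqref{e:gauss}. Otherwise, the fraction attaining $\mathcal N_n(\alpha)$ is one of the $\theta_s$ with $s\le s_n$, and its term approximates $m_n$ by \eqref{e:major}. The other $\theta_s$ with $s\le s_n$ satisfy $|\alpha-\theta_s|\ge2^{-3s_n}$, so \eqref{e:vdc} controls their terms.

Next, fix $n_1$, and put $\rho_n:=\max_{\gamma_2\ge1}|(\delta_n\beta)_\gamma|$. This at least doubles when $n_2$ increases by one. Oddness in $t_2$ and \eqref{e:vdc} give $|\Psi_n(\beta)|\lesssim\min\{\rho_n,\rho_n^{-c}\}$. Consequently
\begin{equation}\label{e:row}
\sum_{n_2}|\Psi_n(\beta)|\lesssim1,
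\end{equation}
and this sum is $O(2^{-cr})$ once $O(r)$ terms are removed. The same holds with $n_1$ and $n_2$ exchanged.

For $j>j_0$, let $X_j:=\{n:r_{j-1}<\un\le r_j\}$. If $n\in X_j$, some variable is frozen at each level $\ge j$, so the slices at these levels are admissible. With $B$ large, Proposition \ref{p:step} gives
\[
\sum_{n\in X_j}|m_n-\E_n[F\chi_j]|\lesssim r_j^{-1}.
\]
Nothing is frozen at level $j-2$, so for $j'=j-2$ the function $V$ of Lemma \ref{l:count} depends only on $n$. We thus obtain a set $Y_j\subset X_j$ of size $O(r_j^4)$ with $\sum_{X_j\smallsetminus Y_j}|m_n|\lesssim r_j^{-1}$. By the preceding paragraph, adding $O(r_j^3)$ indices to $Y_j$ gives the same bound for $\tilde m_n$. On $Y_j$ we use \eqref{e:single}. Altogether, $\sum_{X_j}|m_n-\tilde m_n|\lesssim r_j^{-1}$.

The indices with $\un\le r_{j_0}$ contribute $O(1)$, by Proposition \ref{p:step}, Lemma \ref{l:count} and \eqref{e:row}. Hence $m=\sum_n\tilde m_n+O(1)$. Finally, \eqref{e:row} gives
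\[
\sum_n\tilde m_n=\sum_sG(\theta_s)\big(\Psi(\alpha-\theta_s)+O(s)\big),
\]
and the errors are summable by \eqref{e:gauss}.
\end{proof}

\subsection{Analytic Estimates}
Call $\beta\in W$ \emph{regular} if $0<|\beta_\gamma|\le1$ for all $\gamma\in\Gamma_P$. For such $\beta$, set
\[
u(\beta)_\gamma:=-\log_2|\beta_\gamma|,\qquad\beta^v(s):=\sum_j\beta_{jv}s^j,\qquad\Lambda(\beta):=\sum_{v\in\mathcal R}\ell_v(u(\beta))J(\beta^v).
\]
The functions $y_v$ and $\ell_v$ are continuous, homogeneous of degree one, and piecewise linear with rational coefficients. The integral $J(g)$ is invariant under positive dilations of $s$. If $|g|\approx1$, then \eqref{e:vdc} bounds the part of $J(g)$ over $|s|\ge R$ by $O(R^{-c})$. It follows that $J$ is bounded, and that it is H\"older continuous on $\{|g|\approx1\}$.

\begin{lemma}\label{l:edges}
Define $\Lambda_N$ as $\Lambda$, but with the segment in $\ell_v$ intersected with $\Pi:=[0,\log_2N_1]\times[0,\log_2N_2]$. Then $\Psi(\beta)=2\log2\cdot\Lambda_N(\beta)+O(1)$, uniformly in $N$ and in regular $\beta$.
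\end{lemma}

\begin{proof}
Write $u=u(\beta)$. We have $\Psi(\beta)=(\log2)^2\int_\Pi\Theta_\beta$. For a primitive $v\in\Z_{\ge0}^2$, let $\Theta^v:=\Theta_Q$ with $Q(t)=\beta^v(t^v)$. This vanishes unless $v\in\mathcal R$, in which case
\[
\Theta^v(x)=2f_v(v\cdot x),\qquad f_v(y):=e(\beta^v(2^y))-e(\beta^v(-2^y)).
\]
Let $\Pi_v$ be the set of $x\in\Pi$ with $\gamma\cdot x\le u_\gamma$ for all $\gamma\in\Gamma_P$ that are not multiples of $v$.

Consider the lines $\gamma\cdot x=u_\gamma$ and the four lines bounding $\Pi$. Call an intersection of two non-parallel lines a \emph{corner}. We claim that if a unit lattice square $E$ has distance $h$ from the set of corners, then
\begin{equation}\label{e:square}
\int_{E\cap\Pi}\Theta_\beta=\sum_{v\in\mathcal R}\int_{E\cap\Pi_v}\Theta^v+O(2^{-ch}).
\end{equation}
We may take $h$ large. The lines within $ch$ of $E$ then have a common primitive normal $v_0$; if there are none, put $v_0=(1,0)$. For each $\gamma$ that is not a multiple of $v_0$, the quantity $2^{\gamma\cdot x}|\beta_\gamma|$ is either \emph{large} ($\ge2^{ch}$) throughout $E$, or \emph{small} ($\le2^{-ch}$) throughout $E$.

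A term with $v\ne v_0$ is $O(2^{-ch})$. This holds pointwise if all multiples of $v$ are small, and by the one-variable case of \eqref{e:vdc} otherwise. Next, if some $\gamma$ that is not a multiple of $v_0$ is large, then $E\cap\Pi_{v_0}$ is empty, and \eqref{e:vdc} controls the left side of \eqref{e:square}. If all such $\gamma$ are small, then $E\cap\Pi_{v_0}=E\cap\Pi$, and $\Theta_\beta=\Theta^{v_0}+O(2^{-ch})$ there. This proves \eqref{e:square}.

There are $O(1)$ corners, so summing over $E$ gives
\[
\int_\Pi\Theta_\beta=2\sum_{v\in\mathcal R}\int_\R f_v(y)w_v(y)\,dy+O(1),
\]
where $w_v(y)$ is the length of $\Pi_v\cap\{v\cdot x=y\}$ divided by $\sqrt{v_1^2+v_2^2}$. No constraint defining $\Pi_v$ has normal $v$, so $w_v$ has Lipschitz constant $O(1)$. The integral of $f_v$ over any subinterval of $[y,y+1]$ is $O(2^{-c|y-y_v(u)|})$: this holds pointwise for $y\le y_v(u)$, and by \eqref{e:vdc} for $y\ge y_v(u)$. Integrating by parts on unit intervals, we may replace $w_v(y)$ by $w_v(y_v(u))$ at a cost of $O(1)$. Since $\int f_v=J(\beta^v)/\log2$, the lemma follows.
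\end{proof}

\begin{lemma}\label{l:arcs}
If every arc has residue zero, then $\Lambda$ is bounded on the regular elements of $W$.
\end{lemma}

\begin{proof}
View the coefficients as linear functionals on $W$. Given a regular $\beta$, select a basis $\gamma^1,\gamma^2,\dots$ of these functionals, where $\gamma^i$ minimizes $|\beta_\gamma|$ among those independent of the previous choices. There are finitely many possible selections. Put $b_i:=\beta_{\gamma^i}$, so that $|b_1|\le|b_2|\le\cdots$. Expanding each functional in this basis, with last nonzero coefficient at $i(\gamma)$, we have
\[
\beta_\gamma=\sum_{i\le i(\gamma)}d_{\gamma i}b_i,\qquad|b_{i(\gamma)}|\le|\beta_\gamma|\lesssim|b_{i(\gamma)}|.
\]
Let $a_i:=-\log_2|b_i|$ and $u[a]_\gamma:=a_{i(\gamma)}$. Then $u(\beta)=u[a]+O(1)$.

Divide $\{a_1\ge a_2\ge\dots\ge0\}$ into finitely many rational simplicial cones, on each of which all the functions $y_v(u[a])$ and $\ell_v(u[a])$ are linear. Write $a=\sum_lh_la^l$, where $h_l\ge0$ and the $a^l$ are integer generators of one cone. Then
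\begin{equation}\label{e:gen}
\Lambda(\beta)=\sum_lh_l\sum_v\ell_v(u[a^l])J(\beta^v)+O(1).
\end{equation}
It suffices to show that the inner sum is $O(2^{-ch_l})$ when $h_l$ is large. If $a^l$ has a zero entry, the polygon defining $\ell_v(u[a^l])$ lies in a coordinate axis, and the inner sum vanishes.

Otherwise, consider the curve in $W$ whose coordinates in our basis are $\lambda^{a^l_i}b_i$. If $i<i'$ and $a_i^l>a_{i'}^l$, then $|b_i|\le2^{-h_l}|b_{i'}|$. So this curve is an arc with orders $u[a^l]$ and leading coefficients $c_\gamma=\beta_\gamma(1+O(2^{-h_l}))$. The functions $u[a]_{jv}-jy_v(u[a])$ are linear and non-negative on the cone. If one of them is nonzero at $a^l$, it is therefore at least $ch_l$ at $a$.

Consequently, after the dilation $s\mapsto2^{y_v(u(\beta))}s$, which makes $|\beta^v|=1$, the polynomials $\beta^v$ and $g_v$ differ by $O(2^{-ch_l})$. By H\"older continuity of $J$, the inner sum in \eqref{e:gen} is the residue of the arc plus $O(2^{-ch_l})$.
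\end{proof}

\subsection{The Proof of Theorem \ref{t:pv}}
Define $\Phi(\alpha):=\sum_sG(\theta_s)\Lambda(\alpha-\theta_s)$, and define $\Phi_N$ in the same way from $\Lambda_N$. We have $\Lambda_N\to\Lambda$ pointwise, and $|\Lambda_N(\beta)|\lesssim\sum_\gamma u(\beta)_\gamma$. This majorant has mean $O(s)$ on $\{\beta\in W:|\beta|\le2^{-As}\}$. For each $s$, the translates of this set by the possible $\theta_s$ are disjoint. So \eqref{e:gauss} and dominated convergence give $\Phi_N\to\Phi$ in $L^1$ of the torus.

By Lemmas \ref{l:transfer} and \ref{l:edges}, $m=2\log2\cdot\Phi_N+O(1)$ almost everywhere. Passing to a weak-$*$ limit of the errors and using Theorem \ref{t:exist}, we find that the multiplier of $H^P$ is $2\log2\cdot\Phi$ plus a bounded function. If all residues vanish, then $\Phi$ is bounded by Lemma \ref{l:arcs} and \eqref{e:gauss}, and $H^P$ is bounded on $\ell^2$.

Conversely, suppose that an arc $\beta(\lambda)$, with orders $u$, has nonzero residue. For small $\sigma,\lambda>0$, consider the nonempty open set
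\[
\mathcal U_{\lambda,\sigma}:=\{\alpha\in W:|\alpha_\gamma/\beta_\gamma(\lambda)-1|<\sigma\text{ for all }\gamma\in\Gamma_P\}.
\]
On this set, $u(\alpha)=u\log_2(1/\lambda)+O(1)$, and the polynomial $\alpha^v(\lambda^{-y_v(u)}s)$ is within $O(\sigma)+o(1)$ of $g_v(s)$ as $\lambda\to0$; here the constants depend on the arc. Fixing $\sigma$ small enough, we get $|\Lambda|\gtrsim\log(1/\lambda)$ on $\mathcal U_{\lambda,3\sigma}$ for all small $\lambda$.

It remains to avoid the nonzero fractions. Let $\mathcal E$ be the set of reals that lie, for some $s\ge1$, within $2^{-As}$ of a nonzero fraction with denominator less than $2^s$. Only those $s$ with $2^{-s}\le2\rho$ contribute to $\mathcal E\cap[-\rho,\rho]$, so this set has measure $O(\rho^{A-2})=o(\rho)$. Hence, for small $\lambda$ and each $\alpha\in\mathcal U_{\lambda,\sigma}$, at least half of the $\tau\in[1,1+\sigma]$ are such that no coefficient of $\tau\alpha$ lies in $\mathcal E$.

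By Fubini's theorem, there is a subset of $\mathcal U_{\lambda,3\sigma}$ of positive measure on which $\theta_1=0$ and no other $\theta_s$ exists. On this subset $\Phi=\Lambda$. Letting $\lambda\to0$ shows that $\Phi\notin L^\infty$, so $H^P$ is not bounded on any $\ell^p$. \qed

\begin{thebibliography}{99}

\bibitem{AO} G. I. Arkhipov, K. I. Oskolkov. \emph{On a special trigonometric series and its applications}. Mat. Sb. 134 (1987).

\bibitem{BMSW} J. Bourgain, M. Mirek, E. M. Stein, J. Wright. \emph{On a multi-parameter variant of the Bellow--Furstenberg problem}. Forum Math. Pi 11 (2023).

\bibitem{CWW1} A. Carbery, S. Wainger, J. Wright. \emph{Double Hilbert transforms along polynomial surfaces in $\R^3$}. Duke Math. J. 101 (2000).

\bibitem{CWW3} A. Carbery, S. Wainger, J. Wright. \emph{Singular integrals and the Newton diagram}. Collect. Math., Vol. Extra (2006).

\bibitem{CWW2} A. Carbery, S. Wainger, J. Wright. \emph{Triple Hilbert transforms along polynomial surfaces in $\R^4$}. Rev. Mat. Iberoam. 25 (2009).

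\bibitem{DR} J. Duoandikoetxea, J. L. Rubio de Francia. \emph{Maximal and singular integral operators via Fourier transform estimates}. Invent. Math. 84 (1986).

\bibitem{G} M. Z. Garaev. \emph{On a multiple trigonometric series}. Acta Arith. 102 (2002).

\bibitem{H+} A. Hejna-{\L}y\.zwa, J. Kim, B. Langowski, M. Mirek, H. Song, J. Wright. \emph{Discrete analogues in harmonic analysis: Multi-parameter Radon averages}. arXiv:2607.18160.

\bibitem{IW} A. D. Ionescu, S. Wainger. \emph{$L^p$ boundedness of discrete singular Radon transforms}. J. Amer. Math. Soc. 19 (2006).

\bibitem{Ki} J. Kim. \emph{Multiple Hilbert transforms associated with polynomials}. Mem. Amer. Math. Soc. 237 (2015).

\bibitem{KS} J. Kim, H. Song. \emph{Multi-parameter exponential sums with product Hilbert kernels}. arXiv:2607.25955.

\bibitem{Kr} B. Krause. \emph{Discrete analogues in harmonic analysis: A theorem of Stein-Wainger}. arXiv:2210.06076.

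\bibitem{M} Yu. Matiyasevich. \emph{Hilbert's Tenth Problem}. MIT Press, 1993.

\bibitem{Pa} S. Patel. \emph{Double Hilbert transforms along polynomial surfaces in $\R^3$}. Glasg. Math. J. 50 (2008).

\bibitem{RS} F. Ricci, E. M. Stein. \emph{Multiparameter singular integrals and maximal functions}. Ann. Inst. Fourier 42 (1992).

\bibitem{SW} E. M. Stein, S. Wainger. \emph{Oscillatory integrals related to Carleson's theorem}. Math. Res. Lett. 8 (2001).

\end{thebibliography}
\end{document}
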